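# Smooth torus diffeomorphisms with an irrational circle factor and uncountably many minimal sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu recently constructed transitive torus homeomorphisms with an irrational circle factor and uncountably many minimal sets. We construct such maps of class $C^\infty$, both among totally irrational pseudo-rotations and in every Dehn-twist class. Kwakkel's question on uniqueness of the minimal set therefore has a negative answer in the smooth category. We also construct a $C^\infty$ diffeomorphism of $\mathbb T^2$ that is semiconjugate to a minimal translation and has a wandering disc.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$. A vector $(\alpha,\beta)$ is *totally irrational* if $1,\alpha,\beta$ are rationally independent. A *totally irrational pseudo-rotation* is a homeomorphism of $\mathbb T^2$, homotopic to the identity, whose rotation set is one such vector. An *essential annular continuum* is a compact connected subset of $\mathbb T^2$ whose complement is an open annulus. It is *thin* if it has empty interior.

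### Previous results

Kwakkel [K] asked whether a totally irrational pseudo-rotation has a unique minimal set. This holds for circle skew products over an irrational rotation [BCJL], and also for such skew products in Dehn-twist classes [HP]. Avila found a counterexample (see [L, Proposition 3.1]). It is a skew product over a Denjoy homeomorphism, so it has wandering annuli and is not $C^2$.

The strongest examples known to us are Liu's [L, Theorems 1.1 and 1.2]. They are area-preserving transitive homeomorphisms with uncountably many uniquely ergodic minimal Cantor sets. They have an irrational circle factor with thin annular fibres, almost all of which are Jordan curves. They exist for every totally irrational vector, and for every irrational rotation number in every Dehn-twist class. They are obtained as $C^0$ limits, and no differentiability is asserted. In the same setting, Liu proves that Jordan fibres on a *residual* set of parameters force uniqueness [L, Theorem 1.3].

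### New results

**Theorem A.** *Let $k\in\mathbb Z$. There are a $C^\infty$ diffeomorphism $f$ of $\mathbb T^2$ homotopic to $(x,y)\mapsto(x,y+kx)$, an irrational number $\alpha$, and a continuous map $\pi:\mathbb T^2\to\mathbb T$ homotopic to $\mathrm{pr}_1$ with $\pi\circ f=\pi+\alpha$, such that:*

1. *If $k=0$, then $f$ is a pseudo-rotation with totally irrational rotation vector $(\alpha,\beta)$.*
2. *$f$ has uncountably many pairwise disjoint uniquely ergodic minimal Cantor sets.*
3. *$f$ is topologically transitive and preserves a nonatomic probability measure of full support.*
4. *Every fibre of $\pi$ is a thin essential annular continuum, and Lebesgue-almost every fibre is a Jordan curve.*

*For each $k$, the numbers $\alpha$ obtained are dense in $\mathbb T$. For $k=0$, the vectors $(\alpha,\beta)$ obtained are dense in $\mathbb T^2$.*

By the Oxtoby–Ulam theorem [OU], $f$ is conjugate to an area-preserving homeomorphism by a map isotopic to the identity. So for these rotation data we get all the conclusions of Liu's two existence theorems, together with topological conjugacy to a $C^\infty$ diffeomorphism. (For $k\neq0$ our coordinates are exchanged relative to [L].) In particular, "residual" cannot be replaced by "full measure" in Liu's uniqueness theorem, even for transitive $C^\infty$ diffeomorphisms. We know of no earlier $C^2$ totally irrational pseudo-rotation with two minimal sets.

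**Theorem B.** *There is a Denjoy homeomorphism $F$ of the circle such that $F\times\mathrm{id}$ is topologically conjugate to a $C^\infty$ diffeomorphism of $\mathbb T^2$. The same holds for some skew products of Avila's form (3.1) with totally irrational rotation vector.*

**Theorem C.** *There is a $C^\infty$ diffeomorphism of $\mathbb T^2$ that has a wandering disc and is semiconjugate to a minimal translation by a map homotopic to the identity.*

Theorem C concerns the wandering domain problem of Norton and Sullivan [NS]. The best regularity we have found proved is McSwiggen's $C^{3-\varepsilon}$ [M]; see [N]. The survey [FS] mentions smooth and analytic examples, but those known to us [WZ, WY] are minimal and so have no wandering domain.

**What is not claimed.** Theorem A gives a dense set of rotation data, whereas Liu's continuous examples realise all of them. Our invariant measure is not claimed to be a smooth area form. In Theorem C we do not claim that only countably many fibres of the semiconjugacy are nontrivial.

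### Method and quoted results

We approximate a Denjoy map by smooth circle maps with one flat periodic orbit. Denjoy's theorem prevents the successive changes from being $C^2$-small. On the torus, the second coordinate lets us realise each change, up to conjugacy, by a $C^\infty$-small perturbation.

The tool is a version of the plugins of Berger, Gourmelon and Helfter [BGH], with additional control of orbits. We prove it in full, using their idea of exploiting a relation $[X,Y]=Y$. The model is Avila's. Pushing the measure into wandering annuli, while disturbing a summable set of fibres, is Liu's idea.

Besides Poincaré's theory of circle homeomorphisms, we use three results.

- **(Q1)** [MZ] The rotation set is upper semicontinuous under uniform convergence of lifts.
- **(Q2)** [L, Lemma 3.3] Let $\psi$ be a monotone degree-one circle map, and let $H_n$ be torus homeomorphisms isotopic to the identity. If $\psi\circ\mathrm{pr}_1\circ H_n^{-1}$ converges uniformly, every fibre of the limit is an essential annular continuum.
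- **(Q3)** [L, Proposition 5.1] Suppose all fibres of an irrational circle factor homotopic to a coordinate projection are thin essential annular continua. Then all but countably many fibres contain no smaller essential annular continuum.

We use the maximum metric on $\mathbb T^2$. The *height* $y(z)$ of a point is its second coordinate.

## 2. Plugs

In this section, diffeomorphisms and vector fields on $\mathbb R^2$ are smooth and commute with $(s,y)\mapsto(s,y+1)$. They therefore descend to $\mathbb R\times\mathbb T$. Put
$$T(s,y)=(s+1,y),\qquad L_\varepsilon(s,y)=(\varepsilon s,y).$$
Let $\mathcal D$ be the group of those diffeomorphisms that commute with $T$, with the $C^\infty$ topology. A vector field is *periodic* if it is $T$-invariant. We write $\exp Z$ for the time-one map of $Z$.

We use the standard *product formula*. Suppose an isotopy $K_t$ with $K_0=\mathrm{id}$ is generated by periodic fields $Z^1_t+Z^2_t$. Then the ordered product of the maps
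$$\exp(Z^2_{j/n}/n)\exp(Z^1_{j/n}/n),\qquad 0\le j<nt,$$
converges to $K_t$ in $\mathcal D$, uniformly in $t\in[0,1]$. This is the convergence of the first-order splitting scheme, applied to the differential equations satisfied by the jets.

### 2.1 A factorisation lemma

Call $\exp Z$ *elementary* if $Z$ does not depend on $s$. A *grid* is a set $\Gamma=\mathbb R\times(y_0+\frac1m\mathbb Z)$. Let $\mathcal D_\Gamma\subset\mathcal D$ be the subgroup preserving each line of $\Gamma$. Any diffeomorphism preserving each of these lines changes heights by at most $1/m$.

Call $K\in\mathcal D_\Gamma$ *cheap* if the following holds for every sequence $(\mathcal U_i)_{i\ge1}$ of neighbourhoods of the identity in $\mathcal D$:

> $K$ is a finite product of elements of $\mathcal D_\Gamma$. Each factor either is elementary, or carries a label $i$ and lies in $\mathcal U_i$. No label is used twice.

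**Lemma 1.** *If a periodic field $Z$ vanishes near $\Gamma$, then $\exp Z$ is cheap.*

*Proof.* Cheap maps form a group. For inverses, use the neighbourhoods $\mathcal U_i^{-1}$. For products, split the labels into two infinite sets. This group is closed: a limit of cheap maps can be written $UK$ with $U\in\mathcal U_1\cap\mathcal D_\Gamma$ and $K$ cheap, and $K$ can be factored using labels $i\ge2$.

Let $\mathfrak a$ be the set of periodic fields whose flows consist of cheap maps. It is closed, and it is a linear space by the product formula. It is invariant under push-forward by cheap maps. Differentiating such push-forwards shows that it is a Lie algebra. It contains every field that is independent of $s$ and tangent to $\Gamma$.

Assume $y_0=0$, and put
$$X=\frac{\sin 2\pi my}{2\pi m}\,\partial_y,\qquad Y=(1-\cos2\pi my)\,\partial_y .$$
Then $[X,Y]=Y$. Hence, for every periodic function $a(s)$,
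$$\exp(aY)=\exp(-\tau X)\,\exp(e^{-\tau}aY)\,\exp(\tau X).$$
The middle factor lies in $\mathcal U_1$ for large $\tau$. So $aY\in\mathfrak a$ for all $a$.

Let $b(y),c(y)$ be periodic functions vanishing near $\Gamma$, and write $\dot b=Yb$. We have
$$[aY,bY]=a\dot b\,Y,\qquad [aY,b\,\partial_s]=a\dot b\,\partial_s-a'b\,Y,\qquad [cY,ab\,\partial_s]=ac\dot b\,\partial_s .$$
The first identity gives $a'\dot bY\in\mathfrak a$. The second, applied to $\dot b$, then gives $a\ddot b\,\partial_s\in\mathfrak a$. The third gives $ac\,(Y^3b)\,\partial_s\in\mathfrak a$.

Since $Y\ne0$ off $\Gamma$, we can choose $b$ with $Y^3b=1$ on the support of $c$. Thus $ac\,\partial_s\in\mathfrak a$ for all $a$ and $c$. The second identity now gives $a'cY\in\mathfrak a$. Also $cY\in\mathfrak a$, so $acY\in\mathfrak a$ for all $a$ and $c$. Expanding $Z$ in a Fourier series in $s$ gives $Z\in\mathfrak a$. ∎

### 2.2 Small plugs with prescribed output

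A *plug on $[a,b]$* is a map $P=\Psi T\Psi^{-1}$ that equals $T$ outside $[a,b]\times\mathbb R$. Here the diffeomorphism $\Psi$ is required to equal the identity for $s\ll0$, and some $K\in\mathcal D$ for $s\gg0$. We call $\Psi$ the *chart* and $K$ the *output*. Iterating $\Psi T=P\Psi$ gives
$$\Psi=\mathrm{id}\ \text{ on }\{s<a+1\},\qquad \Psi^{-1}=K^{-1}\ \text{ on }\{s>b\}.\tag{2.1}$$
Conjugating by a power of $T$ moves a plug without changing its output.

Plugs $P_1,P_2$ on intervals with $b_1<a_2$ can be *concatenated*. By (2.1), the chart $\Psi_2\Psi_1$ defines a plug that equals $P_1$ on $\{s<a_2\}$ and $P_2$ on $\{s\ge a_2\}$. Its output is $K_2K_1$. Moreover $\Psi_2\Psi_1z$ equals $\Psi_1z$ if $\Psi_1z\in\{s<a_2\}$, and equals $\Psi_2K_1z$ otherwise. By induction, the chart $\Psi$ of a finite concatenation, with outputs $E_1,E_2,\dots$, satisfies
$$\Psi z=\Psi_jE_{j-1}\cdots E_1z\quad\text{for some }j\text{ depending on }z.\tag{2.2}$$

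**Proposition 2.** *Given $\ell,\eta>0$ and $r\ge1$, there is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and $\delta>0$, and let $(K_t)_{t\in[0,1]}$ be a smooth isotopy in $\mathcal D$ with $K_0=\mathrm{id}$. For every sufficiently large integer $N$, there is a plug $P$ on $[-\ell/\varepsilon,\ell/\varepsilon]$ with output $T^{-N}K_1$ such that*
$$\|L_\varepsilon PL_\varepsilon^{-1}-\mathrm{id}\|_{C^r}<\eta .$$
*Its chart satisfies $|y(\Psi z)-y(z)|<\delta$ whenever $y(K_tz)$ is independent of $t$.*

It is essential that $\varepsilon_0$ does not depend on the isotopy.

*Proof.* **Constants.** Choose $\eta'<\eta$ such that $\|v\|_{C^r}<\eta'$ implies that the time-one map of $v(x)\partial_x$ is $\eta$-close to the identity in $C^r$. Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ for $|x|\le\ell/2$ and to $1$ for $|x|\ge2\ell/3$. Choose $\varepsilon_0<\ell/3$ with $\varepsilon_0\|\chi_0\|_{C^r}<\eta'/2$.

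For a compact interval $Q$, let $\chi_Q$ be the affine copy of a fixed bump function with values in $[0,1]$. It is supported inside $Q$ and equals $1$ on the middle third. Put $\ell_i=2^{-i-1}\ell$. Choose $0<\lambda_i<\ell_i/100$ with $\lambda_i\|\chi_Q\|_{C^r}<\eta'/2$ when $|Q|=\ell_i$.

**Two kinds of plug.** Fix a smooth function $\omega:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

For $U\in\mathcal D$ near the identity, $z\mapsto z+\omega(s)(Uz-z)$ is the chart of a plug $P_U$ on $[-2,2]$ with output $U$. As $U\to\mathrm{id}$, we have $P_U\to T$. Choose $\mathcal U_i$ so that every $U\in\mathcal U_i$ moves points by less than $\delta/4$ and satisfies
$$\|L_{\lambda_i}P_UL_{\lambda_i}^{-1}-\mathrm{id}\|_{C^r}<\eta .$$

For an elementary map $\exp Z$ and a length $\ell'>0$, consider
$$(s,y)\mapsto\exp\big(\omega(10\lambda s/\ell')Z\big)(s,y).$$
After conjugation by $L_\lambda$, this has the form $(x,y)\mapsto(x+\lambda n(x,y),G_x(y))$. The function $n$ and the diffeomorphisms $G_x$ do not depend on $\lambda$. As $\lambda\to0$, this map converges with all derivatives to a diffeomorphism. So for small $\lambda$ it is the chart of a plug $P$ with output $\exp Z$, on an interval of length $\ell'/(10\lambda)+O(1)$. Moreover $L_\lambda PL_\lambda^{-1}\to\mathrm{id}$ in $C^r$, since $L_\lambda TL_\lambda^{-1}\to\mathrm{id}$.

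For both kinds, the chart preserves each line of a grid if the output does.

**Factorisation.** Take two disjoint grids of mesh less than $\delta/4$. Split the generator of $K_t$ into two fields, each vanishing near one of the grids. The product formula and Lemma 1 give
$$K_1=U\,C_{2n}\cdots C_1 .$$
Here $U\in\mathcal U_1$, each $C_j$ is cheap for one of the grids, and each $C_j\cdots C_1$ is uniformly $\delta/4$-close to some $K_t$. Expand the $C_j$ using disjoint sets of labels $i\ge2$. This writes $K_1=E_M\cdots E_1$, where each factor is elementary or labelled, and the labels are distinct.

Choose disjoint intervals $Q_1<\dots<Q_M$ in $(-\ell/2,\ell/2)$ and speeds $\lambda(j)$ as follows.

- If $E_j$ has label $i$, take $|Q_j|=\ell_i$ and $\lambda(j)=\lambda_i$. These lengths sum to at most $\ell/2$.
- For the elementary factors, take a common small length $\ell'$. Then take $\lambda(j)$ so small that the rescaled plug is $\eta$-close to the identity in $C^r$ and $\lambda(j)\|\chi_{Q_j}\|_{C^r}<\eta'/2$.

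In both cases we may assume that the interval of the $j$th plug has length less than $|Q_j|/(3\lambda(j))-2$.

**Assembly.** For small $w>0$ put
$$v=w+(\varepsilon-w)\chi_0+\sum_j(\lambda(j)-w)\chi_{Q_j}.$$
The supports are disjoint, so $v>0$ and $\|v\|_{C^r}<\eta'$. Solve $\sigma'=v(\sigma)$ with $\sigma(s)=\varepsilon s$ for $s\ll0$. For $s\gg0$ we have $\sigma(s)=\varepsilon(s-N)$, where
$$N=\int_{\mathbb R}\Big(\frac1v-\frac1\varepsilon\Big)dx .$$
This number depends continuously on $w$ and tends to infinity as $w\to0$. So every large integer occurs.

On the preimage of the middle third of $Q_j$, the map $\sigma$ is affine with slope $\lambda(j)$. Translate the $j$th plug by an integer, to an interval $[a_j,b_j]$ such that $[a_j,b_j+1]$ lies in this preimage. Concatenate these plugs and call the resulting chart $\widehat\Psi$. Set
$$\Psi=L_\varepsilon^{-1}\circ(\sigma\times\mathrm{id})\circ\widehat\Psi,\qquad P=\Psi T\Psi^{-1}.$$
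On $\sigma([a_j,b_j])\times\mathbb R$, the map $L_\varepsilon PL_\varepsilon^{-1}$ is a translate of the $j$th rescaled plug. Elsewhere it is the time-one map of $v\,\partial_x$. This gives the required interval, output and $C^r$ bound.

Finally, suppose $y(K_tz)$ is constant. Every $C_j\cdots C_1z$ then has height within $\delta/4$ of $y(z)$. By (2.2), $\widehat\Psi z$ is the image of one of these points under either a map preserving the lines of one grid, or the chart of $U$. Hence $|y(\Psi z)-y(z)|\le\delta/2$. ∎

## 3. The inductive step

Fix disjoint closed arcs $I^0,I^1\subset\mathbb T$ and a smooth map $u:\mathbb T\to\mathbb T$ vanishing outside $I^0\cup I^1$. For a circle homeomorphism $F$, put
$$g_F(x,y)=(F(x),\,y+u(x)).\tag{3.1}$$

An orientation-preserving smooth circle diffeomorphism $F$, with a lift $\widetilde F$, is *admissible of type $p/q$* if:

- it has exactly one periodic orbit, of period $q$ and rotation number $p/q$;
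- the map $A=\widetilde F^q-p$ satisfies $A\ge\mathrm{id}$, and $A-\mathrm{id}$ vanishes to infinite order at the periodic points;
- the arcs $F^jI^i$, for $j\in\mathbb Z$ and $i=0,1$, are pairwise disjoint.

An arc $[x,x']$ is *long* if $A(x)<x'$, and *short* if $A(x)>x'$. Both properties are preserved by $F$.

**Proposition 3.** *Let $F$ be admissible of type $p/q$. Let $S\subset\mathbb T$ be a Cantor set, $B\subset\mathbb T^2$ a nonempty open set, $r\ge1$ and $\eta>0$. There is an integer $d$ with $|d|\ge q/2$ such that, for arbitrarily large $q'$, there exist*

- *an admissible $F'$ of type $p'/q'>p/q$ with $|\widetilde F'-\widetilde F|<\eta$, and*
- *a smooth diffeomorphism $h$ of $\mathbb T^2$ homotopic to the identity,*

*with the following properties, where $g=g_F$ and $g'=g_{F'}$.*

**(a)** *$d_{C^r}(hg'h^{-1},g)<\eta$.*

**(b)** *There are closed arcs $D$ and $V$ such that $d(hz,z)<\eta$ unless $g'^jz\in D\times V$ for some $|j|\le q'$. The arc $D$ contains no periodic point of $F'$, and $V\cap S=\varnothing$.*

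**(c)** *The circle is covered by finitely many closed arcs $X$ with $h(X\times\mathbb T)=X\times\mathbb T$ and $F'^jX\cap X=\varnothing$ for $0<j<q$.*

**(d)** *The set $\mathrm{pr}_1(h^{-1}B)$ contains an arc $E$ that is long for $F'$.*

**(e)** *Some arc $W$ that is short for $F'$ contains $I^0$ and $F'^{-d}I^1$ in its interior.*

*Proof.* **Step 1: a fundamental interval.** Put a periodic point at $0$. The map $F$ cyclically permutes the $q$ gaps of the periodic orbit. For a point $a$ in a gap, the iterates of $\Delta=[a,A(a)]$ tile the union of the gaps.

The quotient of that union by $F$ is a circle, in which $I^0$ and $I^1$ project to disjoint arcs. Choose $a$ projecting outside both. Then $I^i\subset\operatorname{int}F^{j_i}\Delta$ for some $j_0,j_1$. Put $d=j_1-j_0$. Moving $a$ forward past one of the two projected arcs changes $d$ by $\pm q$. We may therefore assume $|d|\ge q/2$.

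Choose $j_2$ such that $B$ meets $\operatorname{int}F^{j_2}\Delta\times\mathbb T$. Let $j_*=\max(q,|j_0|,|j_1|,|j_2|)$.

**Step 2: room for a plug.** Choose an open interval $U\ni0$ such that $U,FU,\dots,F^{q-1}U$ are disjoint. Require also that $U,\dots,F^qU$ have length less than $\eta$ and miss $F^j\Delta$ for $|j|\le j_*$. In particular, $u$ vanishes on them.

Let $P$ be a diffeomorphism of $\mathbb R\times\mathbb T$ that equals $A\times\mathrm{id}$ outside a compact subset of $U\times\mathbb T$. Define $g[P]=g\circ(A^{-1}\times\mathrm{id})\circ P$ on $U\times\mathbb T$, and $g[P]=g$ elsewhere. Then
$$g[P]^l=(F^{l-q}\times\mathrm{id})\circ P\quad\text{on }U\times\mathbb T,\qquad1\le l\le q.\tag{3.2}$$
Choose $\eta_1>0$ so small that $2\eta_1<\min dA/dx$, and that $\|P-A\times\mathrm{id}\|_{C^r}<2\eta_1$ implies $d_{C^r}(g[P],g)<\eta$.

Let $\chi:\mathbb R\to[0,1]$ be a bump function supported in $(-4,4)$ and equal to $1$ on $[-3,3]$. By flatness, we can choose $\ell$ with $[-4\ell,4\ell]\subset U$ and $\|\chi(\cdot/\ell)(A-\mathrm{id})\|_{C^r}<\eta_1$. Take $\varepsilon_0$ from Proposition 2 for $(\ell,\eta_1,r)$. Fix $\varepsilon<\min(\varepsilon_0,\ell/10)$ with $\varepsilon\|\chi(\cdot/\ell)\|_{C^r}<\eta_1$. The diffeomorphism
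$$A_1(x)=A(x)+\chi(x/\ell)\,\big(x+\varepsilon-A(x)\big)$$
satisfies $A_1(x)>x$ on $U$ and $A_1(x)=x+\varepsilon$ on $[-3\ell,3\ell]$.

From now on we conjugate all plugs, charts and outputs by $L_\varepsilon$. Thus $T$ denotes translation by $\varepsilon$. Any plug $P$ on $[-\ell,\ell]$ can be substituted for $A_1\times\mathrm{id}$ on $[-\ell,\ell]\times\mathbb T$, and we again write $g[P]$ for the resulting torus map. If $P$ comes from Proposition 2, then
$$d_{C^r}(g[P],g)<\eta.\tag{3.3}$$

**Step 3: the passage from exit to entrance.** Change $A_1$ inside $[-\ell,\ell]$ to a diffeomorphism $\bar A$ that fixes $0$ and moves every other point of $U$ to the right. Write $\bar g=g[\bar A\times\mathrm{id}]=g_{\bar F}$. This map is only auxiliary.

By (3.2), the only periodic orbit of $\bar F$ is that of $0$. The *floors* $\Delta_j=\bar F^j\Delta$ tile its complement, and $\Delta_j=F^j\Delta$ for $|j|\le j_*$. Let $\Delta_{\rm in}=\Delta_{j_{\rm in}}$ be a floor containing $-2\ell$, and $\Delta_{\rm out}=\Delta_{j_{\rm out}}$ a floor containing $2\ell$. Both have length $\varepsilon$.

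The floors between these two are $\Delta_{j_{\rm in}+iq}$ and $\Delta_{j_{\rm out}-iq}$ for $i\ge1$. All of these floors, including those with $i=0$, lie in $U$. Since $j_*\ge q$, it follows that $j_{\rm out}<-j_*$ and $j_{\rm in}>j_*$.

The floors with $j_{\rm out}\le j\le j_{\rm in}$ miss $[-\ell,\ell]$. Over them, $g[P]=\bar g$ for every plug $P$. Put $M=j_{\rm in}-j_{\rm out}$.

**Step 4: the new circle map.** The arcs $I^i_*=\bar F^{\,j_{\rm out}-j_i}I^i$ are disjoint and lie in $\operatorname{int}\Delta_{\rm out}$. Choose a closed interval $W_*\subset\operatorname{int}\Delta_{\rm out}$ containing both in its interior. Choose a diffeomorphism $G$ of $\Delta_{\rm out}$ that is infinitely tangent to the identity at the endpoints, moves interior points to the right, and satisfies $G(\min W_*)>\max W_*$.

Define $\gamma=G\circ\bar F^{-M}:\Delta_{\rm in}\to\Delta_{\rm out}$, and extend it by $\gamma(x+\varepsilon)=\gamma(x)+\varepsilon$. The extension is a smooth diffeomorphism of $\mathbb R$. Indeed, $\bar F^{-M}$ commutes with $\bar F^q$, which is translation by $\varepsilon$ near both floors, and $G$ does not change the jets at the endpoints.

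For large $N$, choose a diffeomorphism $\xi$ of $\mathbb R$ with
$$\xi^{-1}=\mathrm{id}\ \text{ on }(-\infty,-\ell/2],\qquad \xi^{-1}=\gamma^{-1}+N\varepsilon\ \text{ on }[\ell/2,\infty).$$
Then $\Psi'=\xi\times\mathrm{id}$ is the chart of a plug $P'$ on $[-\ell,\ell]$. Its output is $T^{-N}K$, where $K=\gamma\times\mathrm{id}$. We have $P'^N=K$ on $\Delta_{\rm in}\times\mathbb T$.

Define $F'$ by $g_{F'}=g[P']$, and put $q'=M+Nq$. Since $|FU|<\eta$, we have $|\widetilde F'-\widetilde F|<\eta$. By construction,
$$F'^{q'}=G\quad\text{on }\Delta_{\rm out}.$$

Let $R=\bigcup_{i=0}^{N-1}F'^{iq}\Delta_{\rm in}$. This is the interval between the left endpoints of $\Delta_{\rm in}$ and $\Delta_{\rm out}$. For $0<j<q'$, the arc $F'^j\Delta_{\rm out}$ is either another floor, or lies in $R$, or lies in some $F^lU$ with $0<l<q$. So its interior misses $\Delta_{\rm out}$.

Hence the $q'$ iterates of $\Delta_{\rm out}$ have disjoint interiors. They cover the circle, because $F'^q$ takes the left endpoint of each to its right endpoint. In particular, the circle is tiled by
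$$F'^j\Delta_{\rm out}\quad(0\le j<M)\qquad\text{and}\qquad F'^lR\quad(0\le l<q).\tag{3.4}$$

It follows that $F'$ has exactly one periodic orbit, of period $q'$, with the required sign and flatness. The map $\widetilde F'^q-p$ moves a periodic point to the right, so $p'/q'>p/q$. The interval $W_*$ is short, so its iterates are pairwise disjoint. Since $I^i=F'^{\,j_i-j_{\rm out}}I^i_*$, the map $F'$ is admissible. Property (e) holds with $W=F'^{\,j_0-j_{\rm out}}W_*$.

**Step 5: the small plug.** The data chosen in this paragraph do not depend on $N$. Let
$$B_*=\bar g^{\,j_{\rm out}-j_2}(B)\cap(\operatorname{int}\Delta_{\rm out}\times\mathbb T).$$
Choose $(x_*,y_*)\in B_*$ with $y_*\notin S$. Choose $E_*=[e,e']\subset\operatorname{int}\Delta_{\rm out}$ with $G(e)<e'$. Take closed arcs $D\subset\operatorname{int}\Delta_{\rm out}$ and $V\subset\mathbb T\setminus S$ whose interiors contain $E_*\cup\{x_*\}$ and $y_*$ respectively. There is a horizontal field $Z$, supported in $D\times V$, whose time-one map sends $E_*\times\{y_*\}$ into $B_*$. It suffices to contract strongly towards $x_*$.

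Let $\phi_{\rm out}^t$ and $\phi_{\rm in}^t$ be the flows of the $T$-periodic extensions of $Z$ and $(\bar g^M)_*Z$. Omit $t$ when $t=1$. Join the identity to $\phi_{\rm out}K\phi_{\rm in}^{-1}$ by following the three paths
$$\phi_{\rm in}^{-t},\qquad\big(((1-t)\,\mathrm{id}+t\gamma)\times\mathrm{id}\big)\circ\phi_{\rm in}^{-1},\qquad\phi_{\rm out}^tK\phi_{\rm in}^{-1},\tag{3.5}$$
smoothly reparametrised.

Apply Proposition 2 to this isotopy with $\delta=\eta$, using the same large $N$ as in Step 4. We get a plug $P^*$ with chart $\Psi^*$ and output $T^{-N}\phi_{\rm out}K\phi_{\rm in}^{-1}$. Put $g^*=g[P^*]$.

**Step 6: the conjugacy.** The map $h_R=\Psi^*\phi_{\rm in}\Psi'^{-1}$ satisfies $h_RP'=P^*h_R$. By (2.1), it equals $\phi_{\rm in}$ for $x<-\ell-\varepsilon$ and $\phi_{\rm out}$ for $x>\ell+\varepsilon$. So it preserves $R\times\mathbb T$, and its lift to $R\times\mathbb R$ is the identity near both boundary lines.

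On the annuli over the tiles (3.4), define
$$h=g^{*j}\phi_{\rm out}\,g'^{-j}\ \text{ over }F'^j\Delta_{\rm out},\qquad h=g^{*l}h_R\,g'^{-l}\ \text{ over }F'^lR .$$
We have $g^*=g'\circ(P'^{-1}P^*)$, and the lift of $P'^{-1}P^*$ is supported in $\operatorname{int}R\times\mathbb R$. Therefore each piece of $h$ preserves its annulus and has a lift equal to the identity near both boundary lines. So $h$ is a smooth diffeomorphism homotopic to the identity.

The relation $hg'=g^*h$ holds by definition, except over the last tile of each family in (3.4).

- Over $F'^{M-1}\Delta_{\rm out}$, it holds because $h=\phi_{\rm in}=\bar g^M\phi_{\rm out}\bar g^{-M}$ over $\Delta_{\rm in}$.
- Over $F'^{q-1}R$, it follows from (3.2) and $h_RP'=P^*h_R$. Indeed, $P'(R\times\mathbb T)\subset(R\cup\Delta_{\rm out})\times\mathbb T$, and $h=h_R$ on this set.

Now (3.3) gives (a). Every tile is an $F'$-iterate of a subset of $U$, which gives (c). Property (d) holds with $E=F'^{\,j_2-j_{\rm out}}E_*$.

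To prove (b), suppose that $g'^jz\notin D\times V$ for all $|j|\le q'$. If $z$ lies over a tile of the first family, then $hz=z$. Otherwise write $z=g'^lP'^iz_0$, with $z_0\in\Delta_{\rm in}\times\mathbb T$, $0\le i<N$ and $0\le l<q$. The points $z$ and $z_0$ have the same height. The horizontal displacement of $z$ under $h$ is at most $|F^lU|<\eta$.

The points $g'^{-M}z_0$ and $Kz_0=g'^{Nq}z_0$ lie outside $D\times V$. So $z_0$ is fixed by the flow $\phi^t_{\rm in}$, and $Kz_0$ by the flow $\phi^t_{\rm out}$. Hence the isotopy (3.5) preserves the height of every $T^nz_0$. By Proposition 2, each point
$$h_RP'^nz_0=\Psi^*T^nz_0$$
has height within $\eta$ of $y(z_0)$. By (3.2), $hz$ has the height of this point for $n=i$ if $l=0$, and for $n=i+1$ if $l>0$. This proves (b). ∎

**Remark 4.** If we take $Z=0$ in Step 5, we lose (d) but obtain $d(hz,z)<\eta$ for every $z$.

## 4. Proofs of Theorems A and B

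### 4.1 The sequence

Fix a reduced fraction $p_0/q_0$. Take a smooth nonnegative $1/q_0$-periodic vector field on $\mathbb T$ that vanishes exactly on $\frac1{q_0}\mathbb Z$, to infinite order. Let $F_0$ be its time-one map composed with rotation by $p_0/q_0$. Let $I^0,I^1$ be small arcs around nonperiodic points on distinct orbits. Then $F_0$ is admissible.

If $k\ne0$, let $u$ have degree $k$. If $k=0$, let $J$ be the complementary arc running positively from $I^0$ to $I^1$. In this case let $u$ be the projection of a real function $\tilde u$ that equals $1$ on $J$ and $0$ on the other complementary arc.

Fix a Cantor set $S$. Fix open balls $B_n$ such that every nonempty open set contains some doubled ball $2B_n$. Put $H_0=\mathrm{id}$.

At stage $n$, apply Proposition 3 to $F_n$ and $B=H_n^{-1}B_n$, with parameters $r_n,\eta_n$. This gives $F_{n+1}$ and $h_n,d_n,D_n,V_n,E_n,W_n$. We require $q_{n+1}\ge\max(2q_n,n|d_n|)$. Put
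$$g_n=g_{F_n},\qquad H_{n+1}=H_nh_n,\qquad f_n=H_ng_nH_n^{-1}.$$

Before choosing $\eta_n$, choose $\varepsilon_n>0$ with $\varepsilon_n\le\varepsilon_{n-1}/2$ (for $n\ge1$), with $2\varepsilon_n$ less than the radius of $B_n$, and with
$$d(z,z')\ge2^{-n}\ \Longrightarrow\ d(H_nz,H_nz')>4\varepsilon_n.\tag{4.1}$$
Then take $\eta_n$ so small that
$$d(z,z')\le\eta_n\ \Longrightarrow\ d(H_nz,H_nz')\le\varepsilon_n.\tag{4.2}$$

By (a), we can place $f_{n+1}$ in any $C^\infty$ neighbourhood of $f_n$. We can also place $F_{n+1}$ in any $C^0$ neighbourhood of $F_n$. Using nested closed balls for complete metrics, we arrange that
$$f_n\to f\ \text{ in }\mathrm{Diff}^\infty(\mathbb T^2),\qquad F_n\to F\ \text{ in }\mathrm{Homeo}(\mathbb T).$$
Moreover, $f$ and $F$ can be kept in any neighbourhoods of $f_n$ and $F_n$ that are specified before $r_n,\eta_n$ are chosen.

Write $g=g_F$. Let $\alpha$ be the rotation number of $\widetilde F$, and $\nu$ any $F$-invariant probability measure. Each condition below holds for all $F$ close enough to $F_{n+1}$. We may therefore assume all of them, for every $n$.

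1. $q_{n+1}|q_{n+1}\alpha-p_{n+1}|<2^{-n}$.
2. $d_{C^0}(H_{n+1}gH_{n+1}^{-1},f_{n+1})<2^{-n}$.
3. $d_{C^0}(g^j,g_{n+1}^j)<\operatorname{dist}(V_n,S)$ for $|j|\le q_{n+1}$.
4. $\nu(\widehat D_n)<2^{-n-1}/q_{n+1}$, where $\widehat D_n=\bigcup_{|j|\le q_{n+1}}F_{n+1}^jD_n$.
5. The arcs $X$ from (c) satisfy $F^jX\cap X=\varnothing$ for $0<j<q_n$. Also $F^{-d_n}I^1\subset W_n$. With respect to $\widetilde F^{q_{n+1}}-p_{n+1}$, the arc $E_n$ is long and $W_n$ is short.

For condition 4, note that the only $F_{n+1}$-invariant probability measure is carried by the periodic orbit, which misses the compact set $\widehat D_n$. Invariant measures of nearby maps are weakly close to it.

The fractions $p_n/q_n$ increase strictly to $\alpha$. Hence
$$\theta_n:=q_n\alpha-p_n\ge1/q_{n+1}>0.$$
By condition 1, $\theta_n\to0$, so $\alpha$ is irrational. Thus $\nu$ is unique. There is a monotone degree-one map $\psi$ with $\psi F=\psi+\alpha$ and $\psi_*\nu=\mathrm{Leb}$. Every arc $[x,\widetilde F^{q_n}x-p_n]$ has $\nu$-measure $\theta_n$. Condition 5 therefore gives
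$$\nu(X)\le1/q_n,\qquad\nu(E_n)\ge1/q_{n+2},\qquad\nu(W_n)\le\theta_{n+1}.\tag{4.3}$$

### 4.2 The factor and the minimal sets

Put $\pi_n=\psi\circ\mathrm{pr}_1\circ H_n^{-1}$. By (c) and (4.3), $d_{C^0}(\pi_{n+1},\pi_n)\le1/q_n$. So $\pi_n$ converges uniformly to a map $\pi$ homotopic to $\mathrm{pr}_1$. By condition 2, $H_ngH_n^{-1}\to f$ uniformly. Hence $\pi f=\pi+\alpha$, and $f$ is in the required homotopy class.

Consider the increasing compact sets
$$Y_n=\{z:d(h_mz,z)\le\eta_m\text{ for all }m\ge n\},$$
and their union $Y$. By (4.2), $H_m$ converges uniformly on each $Y_n$ to a map $H$, and
$$d(Hz,H_mz)\le2\varepsilon_m\qquad(z\in Y_n,\ m\ge n).\tag{4.4}$$
By (4.1) and (4.4), $H$ is injective on $Y$. So it embeds each $Y_n$. Passing to the limit gives $\pi H=\psi\circ\mathrm{pr}_1$ on $Y$, and $fH=Hg$ on $Y\cap g^{-1}Y$.

Disjointness of open arcs passes to the limit, so the interiors of $I^0$ and $I^1$ are wandering for $F$. Thus $F$ is a Denjoy homeomorphism. Its minimal Cantor set $\Omega$ misses these interiors, so $u=0$ on $\Omega$. Each $\Omega\times\{s\}$ is therefore a uniquely ergodic minimal set of $g$.

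By condition 3 and (b), we have $\Omega\times S\subset Y_0$. Hence the sets
$$H(\Omega\times\{s\}),\qquad s\in S,$$
are pairwise disjoint uniquely ergodic minimal Cantor sets of $f$.

### 4.3 The measure and the fibres

By (b), $\{x\}\times\mathbb T\subset Y_n$ whenever $x\notin\bigcup_{m\ge n}\widehat D_m$. By condition 4 and the Borel–Cantelli lemma, $\nu$-almost every vertical circle lies in some $Y_n$. So
$$\mu=H_*(\nu\times\mathrm{Leb})$$
is a well-defined $f$-invariant probability measure, and $\pi_*\mu=\mathrm{Leb}$. In particular, $\mu$ is nonatomic.

Condition 4 and (4.3) give
$$\sum_{m>n}\nu(\widehat D_m)\le\frac1{2q_{n+2}}<\nu(E_n).$$
Thus a set of $x\in E_n$ of positive measure satisfies $\{x\}\times\mathbb T\subset Y_{n+1}$. By (d), each such circle contains an open arc that $H_{n+1}$ maps into $B_n$. By (4.4), $H$ maps this arc into $2B_n$. Fubini's theorem gives $\mu(2B_n)>0$, so $\mu$ has full support.

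Each fibre of $\pi$ is $\mu$-null, hence thin. It is an essential annular continuum by (Q2).

If $\{x\}\times\mathbb T\subset Y_n$, its image under $H$ is a Jordan curve in $\pi^{-1}(\psi(x))$. This curve is essential, being a uniform limit of essential loops. So Lebesgue-almost every fibre contains an essential Jordan curve. By (Q3), almost every fibre equals that curve.

### 4.4 The rotation vector

Let $k=0$. Unique ergodicity of $F$ shows that $g$ has the single rotation vector $(\alpha,\beta)$, where
$$\beta=\int\tilde u\,d\nu=\nu(J)\equiv\psi(I^1)-\psi(I^0)\pmod1 .$$

By (Q1), the diameter of the rotation set of $g_n$ tends to zero. The same holds for its conjugate $f_n$. Again by (Q1), we can require in the construction that the diameter for $f$ exceed that for $f_n$ by at most $2^{-n}$. So $f$ is a pseudo-rotation. Since $H_ngH_n^{-1}\to f$, (Q1) identifies its rotation vector as $(\alpha,\beta)$ modulo $\mathbb Z^2$.

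Write $\|\cdot\|$ for the distance to $\mathbb Z$. The arc $W_n$ contains $I^0$ and $F^{-d_n}I^1$, so (4.3) gives
$$\|\beta-d_n\alpha\|\le\theta_{n+1}.$$
Suppose that $m\beta-l\alpha\in\mathbb Z$ for integers $l$ and $m\ne0$. Put $i_n=l-md_n$. We have $|d_n|\to\infty$ and $d_n/q_{n+1}\to0$, so $0<|i_n|<q_{n+1}$ for large $n$. Therefore
$$\frac1{q_{n+1}}-\theta_{n+1}\le\|i_n\alpha\|\le|m|\,\theta_{n+1}.$$
This contradicts condition 1. Hence $(\alpha,\beta)$ is totally irrational.

For the density statements, keep $F$ close to $F_0$. Then $\alpha$ is close to $p_0/q_0$, for any $k$. When $k=0$, the number $\beta=\nu(J)$ is close to $j/q_0$, where $j$ counts the periodic points of $F_0$ in $J$. Both $p_0/q_0$ and $j\in\{1,\dots,q_0-1\}$ can be prescribed.

### 4.5 Transitivity

Let $O$ be a component of a nonempty invariant open set. Since $\mu(O)>0$, we have $f^pO=O$ for some $p\ge1$. Let $\widetilde O$ be a component of its preimage in $\mathbb R^2$. Let $\Phi$ be a lift of $f^p$ preserving $\widetilde O$, and let $\Lambda\subset\mathbb Z^2$ be the stabiliser of $\widetilde O$.

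By Poincaré recurrence, there are $z\in\widetilde O$, $n_i\to\infty$ and $v_i\in\mathbb Z^2$ with $\Phi^{n_i}z-v_i\to z$. Then $v_i\in\Lambda$ for large $i$. We claim that $\Lambda$ has rank two.

- If $k=0$, then $v_i/n_i$ tends to a vector in $p(\alpha,\beta)+\mathbb Z^2$. Such a vector lies on no rational line, which proves the claim.
- If $k\ne0$, the factor $\pi$ shows that the first coordinate of $v_i/n_i$ tends to a number in $p\alpha+\mathbb Z$. So $\Lambda$ contains some $(a,b)$ with $a\ne0$. Since $\Phi$ preserves $\widetilde O$, it also contains $(a,b+pka)$.

Thus $O$ contains loops in two independent homology classes. By intersection numbers, any two nonempty invariant open sets meet.

So for nonempty open sets $U,V$, some $f^jU\cap V$ with $j\in\mathbb Z$ is nonempty. This open set returns to itself at arbitrarily large times, so $j$ can be taken positive. This completes the proof of Theorem A. ∎

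**Proof of Theorem B.** Run the same construction using Remark 4, and omit the conditions involving $D_n,V_n,E_n$. Then $Y_0=\mathbb T^2$. So $H$ is a continuous injection of the torus into itself, hence a homeomorphism, and $f=Hg_FH^{-1}$. For the first assertion take $u=0$. For the second take $u$ as in the case $k=0$, and use §4.4. ∎

## 5. Proof of Theorem C

This section is independent of the previous ones. We use approximation by conjugation [AK]. We deform two directions alternately, as in the constructions of Yoccoz and Fayad with alternating denominators (see [F]). The integer chosen at one stage makes the perturbation at the *next* stage small, uniformly in the next choice.

Fix a smooth $1$-periodic function $a\ge0$ that has a zero and satisfies $a\ge2$ on $[-\frac13,\frac13]$. For large $\tau$ there is $\varepsilon(\tau)\in(0,1)$ with
$$\int_0^1\frac{ds}{a(s)+\varepsilon(\tau)}=\tau .$$
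Let $\xi_\tau$ solve $\xi'=\tau\,(a(\xi)+\varepsilon(\tau))$ with $\xi(0)=0$. Then $\xi_\tau(s+1)=\xi_\tau(s)+1$.

**The induction.** At stage $n$ we have:

- a vector $\rho_n\in\mathbb Q^2$, of order $Q_n$ modulo $\mathbb Z^2$;
- a basis $(u_n,v_n)$ of the lattice $\Lambda_n=\mathbb Z^2+\mathbb Z\rho_n$, with associated linear coordinates $(s_n,t_n)$;
- a diffeomorphism $H_n$ of $\mathbb R^2$ commuting with $\mathbb Z^2$.

Start with $\rho_0=0$, the standard basis, and $H_0=\mathrm{id}$. Put $f_n=H_nR_{\rho_n}H_n^{-1}$, where $R_\rho$ is translation by $\rho$.

Write $u_n=z+m\rho_n$ and $v_n=z'+m'\rho_n$, with $z,z'\in\mathbb Z^2$, $m,m'\in\mathbb Z$ and $|m'|\le Q_n/2$. For a large integer $N_n$, set
$$Q_{n+1}=N_nQ_n-m,\qquad\tau_n=\frac{Q_{n+1}}{Q_n},\qquad\rho_{n+1}=\rho_n+\frac{u_n}{Q_{n+1}},$$
$$u_{n+1}=v_n+\frac{m'u_n}{Q_{n+1}},\qquad v_{n+1}=\frac{u_n}{\tau_n}.$$
The triples $(z,m)$, $(z',m')$ and $(-Q_n\rho_n,Q_n)$ form a basis of $\mathbb Z^3$. The map $(w,j)\mapsto w+j\rho_{n+1}$ sends them to $N_nv_{n+1}$, $u_{n+1}$ and $v_{n+1}$. So $(u_{n+1},v_{n+1})$ is a basis of $\Lambda_{n+1}$. Its covolume is $1/Q_{n+1}$, so $\rho_{n+1}$ has order $Q_{n+1}$. The new coordinates are
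$$s_{n+1}=t_n,\qquad t_{n+1}=\tau_ns_n-\frac{m'}{Q_n}t_n.\tag{5.1}$$

Define $h_n(su_n+tv_n)=\xi_{\tau_n}(s)u_n+tv_n$. This map commutes with $\Lambda_n$. Put $H_{n+1}=H_nh_n$.

**Smooth convergence.** Let $X_n=(a(s_n)+\varepsilon(\tau_n))\,u_n$. Regarding $u_n,v_n$ as constant fields, we have $(h_n)_*u_n=\tau_nX_n$ and $(h_n)_*v_n=v_n$. Hence
$$f_{n+1}=f_n\circ\exp\big((H_n)_*X_n/Q_n\big).\tag{5.2}$$
The right side depends on $N_n$ only through $\varepsilon(\tau_n)\in[0,1]$. So $f_{n+1}$ stays in a compact subset of $\mathrm{Diff}^\infty(\mathbb T^2)$ as $N_n$ varies.

Since $h_n$ preserves $t_n=s_{n+1}$, we also have
$$(H_{n+1})_*X_{n+1}=(H_n)_*\Big[\big(a(t_n)+\varepsilon(\tau_{n+1})\big)\Big(v_n+\frac{m'}{Q_n}X_n\Big)\Big].$$
Every $C^r$ norm of this field is bounded independently of both $N_n$ and $N_{n+1}$. In (5.2) at the next stage, it is divided by $Q_{n+1}$.

Fix a complete metric on $\mathrm{Diff}^\infty(\mathbb T^2)$. For large $N_n$, the distance from $f_{n+1}$ to $f_{n+2}$ is therefore less than $2^{-n}$, whatever $N_{n+1}$ is. So $f_n$ converges to a smooth diffeomorphism $f$.

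**The semiconjugacy.** Take $N_n$ large enough that $|v_{n+1}|<2^{-n}$. Since $|u_{n+1}|\le|v_n|+|v_{n+1}|$, we get $\sum|u_n|<\infty$. In particular, $\rho_n$ converges to some $\rho$.

Enumerate the rational affine lines. By taking $N_n,N_{n+1},\dots$ large, we keep $\rho$ off each of the first $n$ lines that does not contain $\rho_n$. No three consecutive $\rho_n$ are collinear, because $u_n$ and $u_{n+1}$ are independent. So every rational line is eventually excluded, and $\rho$ is totally irrational.

Since $|h_n^{-1}-\mathrm{id}|\le|u_n|$, the maps $H_n^{-1}$ converge uniformly to a map $\Pi$ commuting with $\mathbb Z^2$. It satisfies $\Pi f=R_\rho\Pi$.

**The wandering disc.** Let $C_n=\{|s_n|\le\frac13,\ |t_n|\le\frac13\}$. Since $a\ge2$ on $[-\frac13,\frac13]$, we have $|s_n|\le1/(6\tau_n)$ on $h_n^{-1}C_n$. By (5.1) and $|m'|\le Q_n/2$, this gives $h_n^{-1}C_n\subset C_{n+1}$.

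Thus $H_n^{-1}C_0\subset C_n$, and the sets $C_n$ shrink to the origin. Hence $\Pi(C_0)=\{0\}$, and $\Pi(f^jC_0)=\{j\rho\}$ for all $j$. These points are distinct in $\mathbb T^2$, so the iterates of the disc $C_0$ are pairwise disjoint. ∎
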